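# Decremental distance oracles with stretch O(k log k) against an adaptive adversary

Claude

*Autonomous unpublished manuscript*

## Abstract

We maintain approximate all-pairs distances in a weighted undirected graph under edge deletions. Against an oblivious adversary, total update time $mn^{1/k+o(1)}$ suffices for stretch about $2k-1$. Against an adaptive adversary, the best known stretch at this running time was $2^{\mathrm{poly}(k)}$. We obtain stretch $O(k\log k)$, with query time $O(\log\log n)$. For the underlying problem of maintaining a neighborhood cover, our trade-off is optimal up to a factor $O(\log k)$ in the stretch.

The proof builds on the idea of Hassidim, Kaplan, Mansour, Matias and Stemmer: protect an algorithm's internal randomness with a differentially private mechanism. Here the protected data are the random sources of shortest-path computations.

## 1. Introduction

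Let $G$ be a simple undirected graph with $n$ vertices, initially $m$ edges, and integer lengths in $[1,n^{O(1)}]$. We assume $m\ge n$; otherwise replace $m$ by $n$ in all bounds. An adversary deletes edges and asks distance queries. A *decremental distance oracle of stretch $\alpha$* answers a query $(u,v)$ with a number in $[d_G(u,v),\alpha\, d_G(u,v)]$.

An *oblivious* adversary fixes its operations in advance. An *adaptive* adversary is computationally unbounded and chooses each operation after seeing all previous outputs. It does not see the algorithm's coins, memory or running time.

### 1.1 Previous results

The table shows the stretch known for total update time $mn^{1/k+o(1)}$ and polylogarithmic query time, for constant $k$.

| Reference | Stretch | Adversary |
|---|---|---|
| Chechik [Che18], see also [LN22] | $(2+\varepsilon)k-1$ | oblivious |
| Chuzhoy [Chu21] | $(\log n)^{2^{O(k)}}$ | adaptive |
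| Chuzhoy and Zhang [CZ23] | $(\log\log n)^{2^{O(k^3)}}$ | adaptive |
| Haeupler, Long and Saranurak [HLS24] | $2^{\mathrm{poly}(k)}$ | adaptive |
| **This paper** | $O(k\log k)$ | adaptive |

The first row essentially matches the static oracle of Thorup and Zwick [TZ05]. Reaching this trade-off without the obliviousness assumption is a well-known open problem; see the introductions of [Chu21] and [HLS24].

Other adaptive results give stretch $n^{o(1)}$ in time $m^{1+o(1)}$ [BPS21, KMP24], or stretch $1+\varepsilon$ in time $mn^{1+o(1)}$ [BPS21]. Stretch $\mathrm{poly}(k)$ was recently obtained for the different problem of handling one batch of edge failures after polynomial-time preprocessing [HLRS26]. To my knowledge, [HLS24] remains the best adaptive trade-off, even for deletions only and distance queries only.

### 1.2 Results

"With high probability" means with probability at least $1-n^{-c}$, for any desired constant $c$. The notation $\tilde O$ hides factors polylogarithmic in $n$. Total update time includes preprocessing.

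**Theorem 1.** For every integer $k\ge2$ there is a randomized decremental distance oracle with stretch $O(k\log k)$, total update time $mn^{1/k+o(1)}$, and query time $O(\log\log n)$. Against any adaptive adversary, with high probability all answers are correct and the time bound holds.

Equivalently, every sufficiently large stretch $\alpha$ is achievable in time $mn^{O(\log\alpha/\alpha)+o(1)}$. The previous exponent was $(\log\alpha)^{-\Theta(1)}$.

A *$(D,\alpha)$-cover* is a family of vertex sets, called clusters, with two properties:

- Every vertex $u$ has a designated cluster $\mathrm{Cl}(u)$ containing all vertices within distance $D$ of $u$.
- Any two vertices of a cluster are within distance $\alpha D$ in $G$.

**Theorem 2.** For integers $k\ge2$ and $1\le D\le n^{O(1)}$, one can maintain a $(D,O(k\log k))$-cover under edge deletions in total time
$$\tilde O\big(mn^{1/k}\cdot\min\{D,\,n^{o(1)}\}\big).$$
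The test "$v\in\mathrm{Cl}(u)$?" takes $O(1)$ time. These guarantees hold with high probability against an adaptive adversary that sees the whole cover.

For example, $k=\lceil\log n\rceil$ gives diameter $O(D\log n\log\log n)$ in total time $\tilde O(mD)$. Even a static $(D,\alpha)$-cover of a sparse graph can require size $n^{1+\Omega(1/\alpha)}$ (Proposition 9). So Theorem 2 determines the optimal exponent for explicit covers up to a factor $O(\log\alpha)$.

**What remains open.** Our stretch exceeds $2k-1$ by a factor $O(\log k)$, and the constants are not optimized. The oracle reports distances but not paths. The algorithm of [HLS24] has further properties that ours lacks: it is deterministic, supports insertions and path queries, and has worst-case update time.

### 1.3 The idea

Distances from a few random sources reveal which vertices have small balls and which clusters have grown in diameter. The obstacle is that an adaptive adversary can locate the sources from the outputs and cut them off. Bernstein, Probst Gutenberg and Saranurak [BPS21] identify random sources as a main cause of the gap between oblivious and adaptive algorithms.

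Hassidim et al. [HKMMS20] met a similar obstacle in streaming. They run independent copies of an oblivious estimator, regard the seeds as a database, and access the copies only through a private mechanism. They pay only when the mechanism reports a change, and about $\sqrt\lambda$ copies support $\lambda$ reports. Beimel et al. [BKM+22] carried this over to dynamic graphs, with polynomial overhead. In our problem $\lambda$ can be of order $n$, so a direct application is too slow.

We keep this architecture and remove the loss from composition. The exponential mechanism [MT07], run on the hidden estimates, proposes a vertex that needs attention or proposes to do nothing. We then compute the proposed vertex's true score and apply a rejection step. While the estimates are accurate, the law of the answer does not depend on the seeds at all. A constant fraction of the proposals are accepted, so it is enough that each reported vertex pays for one exact computation. We design the cover so that it does.

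Several ingredients come from earlier work. Fahrbach et al. [FMP+18] combine exponential perturbations with independent re-estimation to decouple a greedy algorithm from its sketches. Van den Brand et al. [BGJ+22] simulate the Gaussian mechanism on true values using oblivious estimates. Lemma 3 is in the same spirit. Estimating ball sizes from random sources follows Cohen [Coh97]. Our carving uses the ball growing of Awerbuch and Peleg [AP90] with Seymour's thresholds [Sey95]. Recursive carving under deletions appears in [ChZ20, Chu21].

## 2. Preliminaries

Write $B_H(v,r)=\{u:d_H(v,u)\le r\}$, and let $d_H(v,\emptyset)=\infty$. The *mass* of a vertex is $\mu(v)=1+\deg(v)$, with the degree taken in the initial graph. Masses never change. The total mass is $M=2m+n\le n^2$.

We assume $n$ is large. We may also assume $k\le\lceil\log_2n\rceil$, since $n^{1/k}\le2$ beyond that point. Set
$$\kappa=8k,\qquad q=M^{1/\kappa},\qquad \Lambda=\lceil(c+10)\log_2n\rceil .$$
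Then $q^4\le n^{1/k}$. Real arithmetic, including exponentials and logarithms, and biased coin flips are treated as unit-cost operations.

We use three known deterministic data structures.

- **[BPS21, Theorem 1.1].** Given an undirected decremental graph with $n'$ vertices, $m'$ edges and weight ratio $W$, a fixed source, and $\varepsilon>1/\mathrm{polylog}(n')$, one can explicitly maintain $(1+\varepsilon)$-approximate distances from the source to all vertices in total time $m'^{\,1+o(1)}\mathrm{polylog}\,W$.
- **[ES81, Kin99].** With positive integer lengths, exact distances from a source up to depth $\Delta$ can be explicitly maintained under deletions in total time $\tilde O((m'+n')\Delta)$.
- **[HMP01].** A static dictionary on $N$ keys with $O(1)$ lookup time can be built in time $O(N\log N)$.

Fix $D$ until Section 6. Consider a graph with $O(N)$ vertices and edges, where $N\le M$, in which all distances from the source remain $\tilde O(D)$. By the first two results, these distances can be maintained to accuracy $\varepsilon=1/\mathrm{polylog}(n)$ in total time $\tilde O(\tau N)$, where
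$$\tau=\min\{D,n^{o(1)}\}.$$
To apply [BPS21] to a very small graph, attach dummy leaves to the source until there are $2^{\sqrt{\log n}}$ vertices. Then $\varepsilon$ is inverse polylogarithmic in the size of the graph, and the extra cost is $n^{o(1)}$.

## 3. Monitors

### 3.1 Selection that does not reveal the seed

Let $X$ be a finite set of items. A state changes through updates, and each item has a *score* $f(x)\in[0,1]$ determined by the current state. An estimator draws a random seed $\omega$ and then deterministically maintains estimates $\hat f(x)$.

Fix a threshold $\theta>0$ and a gap $\gamma>0$, and put $\eta=\gamma/(2\Lambda)$. The estimates are *accurate* if $|\hat f(x)-f(x)|\le\eta$ for all $x$. We assume only an oblivious guarantee:

> **(O)** After any fixed sequence of updates, the estimates are accurate with probability at least $1-\delta$ over $\omega$.

Define
$$w(z)=2^{\ell(z)},\qquad \ell(z)=\min\big\{2\Lambda,\ \max\{0,\lfloor(z-\theta)/\eta\rfloor\}\big\}.$$
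Thus $w(z)=1$ for $z\le\theta$, and $w(z)=2^{2\Lambda}$ for $z\ge\theta+\gamma$. Changing $z$ by at most $\eta$ changes $w(z)$ by a factor of at most 2.

A *monitor* supports the following operation, which uses fresh coins.

> **Poll.** Repeat until an answer is returned:
> 1. Sample from $X\cup\{\bot\}$, giving each $x$ weight $2w(\hat f(x))$ and giving $\bot$ weight $2^\Lambda$.
> 2. If the sample is $\bot$, return $\bot$.
> 3. If it is an item $x$, *check* it: compute $f(x)$, and return $x$ with probability $\min\{1,\ w(f(x))/(2w(\hat f(x)))\}$. Otherwise the check is *rejected*.

Step 1 is a discretized exponential mechanism.

An answer $x\in X$ is *correct* if $f(x)>\theta$. The answer $\bot$ is *correct* if $f(x)<\theta+\gamma$ for all $x$. The monitor *fails* when it gives an incorrect answer, or when $3\Lambda$ consecutive checks are rejected, counting across polls. Until it fails, a monitor that has returned $t$ items has made at most $3\Lambda(t+1)$ checks.

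**Lemma 3.** Assume (O). Let an environment choose updates and polls adaptively, seeing only the answers to the polls. The probability that the monitor fails during its first $T$ polls is at most
$$T\big(\delta+(|X|+2)2^{-\Lambda}\big).$$

*Proof.* Call a poll accurate if the estimates are accurate when it is made. In an accurate poll, the ratio in Step 3 lies in $[1/4,1]$. Let $Z$ be the total weight in Step 1. One iteration returns $x$ with probability $w(f(x))/Z$, and returns $\bot$ with probability $2^\Lambda/Z$. So, conditional on $\omega$ and the entire past, the answer has the law
$$\pi(x)=\frac{w(f(x))}{2^\Lambda+\sum_yw(f(y))},\qquad \pi(\bot)=\frac{2^\Lambda}{2^\Lambda+\sum_yw(f(y))}.\tag{1}$$
This law depends on the state but not on $\omega$.

*Inaccurate polls.* Fix the environment's coins, and fix $t\le T$. A sequence of answers $a=(a_1,\dots,a_{t-1})$ determines whether there is a $t$-th poll and, if so, all updates before it. It therefore determines the laws $\pi_1,\dots,\pi_{t-1}$ given by (1). Put $P(a)=\prod_{s<t}\pi_s(a_s)$. This is the probability of $a$ in an ideal process that always answers according to (1), so $\sum_aP(a)\le1$.

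If $\omega$ makes the first $t-1$ polls along $a$ accurate, then the real probability of $a$ given $\omega$ is also $P(a)$. Summing over the sequences $a$ that lead to a $t$-th poll,
$$\Pr[\text{poll $t$ is the first inaccurate poll}]\le\sum_aP(a)\,\Pr_\omega[\text{poll $t$ along $a$ is inaccurate}]\le\delta .$$
The last step applies (O) to the fixed update sequence determined by $a$. Hence all of the first $T$ polls are accurate, except with probability $T\delta$.

*Incorrect answers.* Under (1), the items with $f(x)\le\theta$ have total probability at most $|X|2^{-\Lambda}$. If some item has $f(x)\ge\theta+\gamma$, then $\pi(\bot)\le2^{-\Lambda}$. So an accurate poll is incorrect with probability at most $(|X|+1)2^{-\Lambda}$.

*Rejections.* Split the sequence of checks after each accepted check. The first $T$ polls contain at most $T$ such runs. A check in an accurate poll is accepted with conditional probability at least $1/4$. So a given run begins with $3\Lambda$ rejections, all in accurate polls, with probability at most $(3/4)^{3\Lambda}\le2^{-\Lambda}$.

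Adding the three bounds proves the lemma. ∎

### 3.2 Monitoring the distance to a random set

Let $H$ be a decremental subgraph of $G$ with $|V(H)|+|E(H)|\le N\le M$, and let $X\subseteq V(H)$. An update deletes an edge or *retires* an item. A retired item has score and estimate 0.

Let $\mathcal S$ be a fixed distribution on subsets of $V(H)$ that can be sampled in time $\tilde O(N)$. Let $r,b$ be positive integers with $r+b=\tilde O(D)$ and $r/b=\tilde O(1)$. Define
$$F(x)=\frac1b\int_r^{r+b}\Pr_{S\sim\mathcal S}\big[d_H(x,S)>z\big]\,dz.\tag{2}$$

**Lemma 4.** Suppose that $1/\gamma=\tilde O(1)$, and that $|f(x)-F(x)|\le e^{-\Lambda}$ for all unretired items at all times. Then there is a monitor for $f$ that satisfies (O) with $\delta=2ne^{-\Lambda}$. Apart from computing $f$ in checks, it takes total time $\tilde O(\tau N)$, plus $\tilde O(1)$ per poll and per check.

*Proof.* Let $\rho(z)=\min\{1,\max\{0,(z-r)/b\}\}$. Then $F(x)=\mathbb E\,\rho(d_H(x,S))$. The seed consists of $K=\lceil2\Lambda/\eta^2\rceil=\tilde O(1)$ independent samples $S_1,\dots,S_K$ from $\mathcal S$.

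For each $j$, take a copy of $H$ and add a source. Join the source to each vertex of $S_j$ by an edge of length 1, and to every other vertex by an edge of length $r+b+1$. The distance from the source to $x$ is $1+\min\{d_H(x,S_j),r+b\}$. Maintain approximations $\tilde d_j(x)$ of these distances with $\varepsilon=\eta b/(4(r+b+1))$, and set
$$\hat f(x)=\frac1K\sum_{j=1}^K\rho\big(\tilde d_j(x)-1\big).$$

The function $\rho$ is $(1/b)$-Lipschitz and is constant beyond $r+b$. So the $j$-th term is within $\eta/4$ of $\rho(d_H(x,S_j))$. For a fixed graph, Hoeffding's inequality puts the average of these exact values within $\eta/2$ of $F(x)$, except with probability $2e^{-K\eta^2/2}\le2e^{-\Lambda}$. Also $e^{-\Lambda}\le\eta/4$. A union bound over $x$ gives (O).

The $K$ distance structures take total time $\tilde O(\tau N)$. Their estimates are explicit, so this also bounds the number of changes to the estimates. Store the sampling weights in a binary tree with subtree sums. Each change and each sample then takes time $\tilde O(1)$. ∎

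## 4. The algorithm for Theorem 2

Put
$$L=\lceil(\kappa+1)\ln\kappa\rceil,\qquad r_i=3iD,\qquad R=r_L+D=O(Dk\log k).$$

The algorithm maintains a tree of *regions*. A region has a fixed vertex set $U$, of mass $N=\mu(U)$, and a decremental graph $H\subseteq G$ on $U$. All its vertices are initially *live*. To *kill* a vertex in a region, delete its edges from that region's graph, remove it from that region's clusters, and retire it in that region's monitors. Every change to $H$ is passed to the region's monitors.

Regions may overlap. Each vertex of $G$ has one *home* region. The root region is $G$ itself, and initially it is the home of every vertex.

Each region does two things. It carves off small balls as child regions, until every live vertex has a ball of mass at least $N/(2q)$. It then covers the live vertices by at most $2q$ clusters.

### 4.1 Growth monitors and carving

A region with $N\le2q$ has no growth monitors and never carves. For $N>2q$, define
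$$\sigma_i=\frac{N}{\max\{2q,\ N^{(\kappa/(\kappa+1))^i}\}}\qquad(0\le i\le L).$$
We have $(\kappa/(\kappa+1))^L\le1/\kappa$ and $N^{1/\kappa}\le q$. Hence
$$1=\sigma_0\le\sigma_1\le\dots\le\sigma_L=N/(2q).$$
The definition also gives $(N/\sigma_i)^{1+1/\kappa}\ge N/\sigma_{i-1}$. Therefore
$$\sigma_i^{1+1/\kappa}\le\sigma_{i-1}N^{1/\kappa},\qquad\text{and in particular}\qquad\sigma_i\le q\,\sigma_{i-1}.\tag{3}$$

For each $i=1,\dots,L$, the region has a *growth monitor* on the items $U$, built by Lemma 4. It uses $r=r_i$ and $b=D$. The random set contains each $u\in U$ independently with probability $1-e^{-\mu(u)/\sigma_i}$. Thus $\Pr[d_H(v,S)>z]=\exp(-\mu(B_H(v,z))/\sigma_i)$. The score of a live vertex is
$$f_i(v)=\frac1D\int_{r_i}^{r_i+D}\exp\Big(-\min\Big\{\frac{\mu(B_H(v,z))}{\sigma_i},\ \Lambda\Big\}\Big)\,dz,$$
which is within $e^{-\Lambda}$ of (2). We take $\theta=e^{-1-1/\kappa}$ and $\theta+\gamma=e^{-1}$, so that $\gamma\ge1/(6\kappa)$.

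The integrand is nonincreasing in $z$. Comparing $f_i(v)$ with the integrand at the two endpoints shows what correct answers mean:

> **(G1)** If monitor $i$ returns $v$, then $v$ is live and $\mu(B_H(v,r_i))<(1+1/\kappa)\sigma_i$.
>
> **(G2)** If monitor $i$ returns $\bot$, then $\mu(B_H(v,r_i+D))\ge\sigma_i$ for every live $v$.

For $i=0$ the conclusion of (G2) always holds, because $\sigma_0=1$.

A check costs $\tilde O(\sigma_i)$. Run Dijkstra's algorithm from $v$, and stop as soon as the settled mass reaches $\Lambda\sigma_i$, before scanning the edges of the last settled vertex. This scans fewer than $\Lambda\sigma_i$ edges and determines the integrand, which is a step function.

When monitor $i$ returns $v$, we do the following.

> **Carve$(v,i)$.** In the current graph $H$, compute
> $$\mathrm{Core}=B_H(v,r_i-2D),\qquad \mathrm{Mid}=B_H(v,r_i-D),\qquad \mathrm{Out}=B_H(v,r_i).$$
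> 1. Create a child region with graph $H[\mathrm{Out}]$.
> 2. Each vertex of Mid whose home is the present region moves its home to the child.
> 3. Kill the vertices of Core in the present region.

### 4.2 Phases and cluster monitors

The life of a region is divided into *phases*. A phase will start only when the following holds:
$$\mu(B_H(v,R))\ge N/(2q)\quad\text{for every live }v.\tag{4}$$

Let $d_0$ denote distance in $H$ at the start of the phase. Greedily choose a maximal set of live vertices $c_1,\dots,c_p$ at pairwise distance greater than $2R$. Define
$$A_j=\{a:d_0(c_j,a)\le R\},\qquad C_j=\{x:d_0(c_j,x)\le3R\}.$$
The sets $A_j$ are disjoint, so (4) gives $p\le2q$. Give each live vertex $u$ an index $j(u)$ with $d_0(u,c_{j(u)})\le2R$. All this takes $p$ runs of Dijkstra's algorithm.

The sets $C_j$ are the region's clusters. During the phase they lose only killed vertices. The sets $A_j$ stay fixed.

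For each $j$ we create a *cluster monitor* on the items $C_j$, again by Lemma 4. Its random set is a single vertex $a\in A_j$, chosen with probability $\mu(a)/\mu(A_j)$. We take $r=6R$, $b=R$, $f=F$ and $\theta=\gamma=1/4$. A check is one run of Dijkstra's algorithm and costs $\tilde O(N)$. By monotonicity of the integrand in (2), correct answers mean:

> **(C1)** If the monitor returns $x$, then $x\in C_j$ is live, and more than a quarter of the mass of $A_j$ is at distance greater than $6R$ from $x$ in $H$.
>
> **(C2)** If it returns $\bot$, then for every $x\in C_j$, more than half of the mass of $A_j$ is within distance $7R$ of $x$ in $H$.

### 4.3 Updates

> **Repair(region).**
> 1. Poll the growth monitors $1,2,\dots,L$ in this order. As soon as some monitor $i$ returns a vertex $v$, run Carve$(v,i)$ and restart this step. Go to Step 2 when a whole pass returns only $\bot$, or at once if the region has no growth monitors.
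> 2. If the region has no phase yet, start one. Otherwise poll each cluster monitor once. If any of them returns a vertex, discard the current clusters and cluster monitors, and start a new phase.
> 3. Repair each child created in Step 1.

Condition (4) holds throughout Step 2. This is (G2) for $i=L$, and it is trivial when $N\le2q$.

Initially we repair the root. When the adversary deletes an edge, we delete it from every region whose graph contains it, and then repair those regions. To find them, each edge keeps a list of the regions that contained it when they were created.

The cover consists of the current clusters of all regions. The cluster $\mathrm{Cl}(u)$ is $C_{j(u)}$ in the home of $u$.

Every monitor has its own independent randomness. The rest of the algorithm uses nothing from a monitor except its answers.

## 5. Analysis

Lemmas 5–8 are deterministic. They apply to any initial part of the execution in which no monitor has failed.

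**Lemma 5 (correctness).** After initialization and after each deletion is processed, the clusters form a $(D,14R/D)$-cover.

*Proof.* We first prove an invariant: each vertex $u$ is live in its home, and every path of the current graph $G$ that starts at $u$ and has length at most $D$ lies in the home's graph.

This holds initially, and deletions by the adversary preserve it. Consider Carve$(v,i)$ in the home of $u$, and let $P$ be such a path.

- If $u\in\mathrm{Mid}$, every vertex of $P$ is within $r_i$ of $v$ in $H$. So $P$ lies in the child, which is the new home of $u$.
- If $u\notin\mathrm{Mid}$, every vertex of $P$ is at distance greater than $r_i-2D$ from $v$ in $H$. So $P$ avoids Core and survives.

This proves the invariant.

Now suppose $d_G(u,x)\le D$. In the home of $u$ we have $d_H(u,x)\le D$. The vertex $x$ is live there, because killed vertices are isolated. Distances only grow, so $d_0(c_{j(u)},x)\le2R+D\le3R$. Hence $x\in\mathrm{Cl}(u)$.

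For the diameter, note that a region's graph has not changed since Step 2 of its latest repair. If that step started a phase, any two vertices of a cluster are within $6R$ in $H$. Otherwise (C2) holds for every $j$. Then any two vertices of $C_j$ are within $7R$ of a common vertex of $A_j$, and so within $14R$ of each other. Finally, $d_G\le d_H$. ∎

**Lemma 6 (total mass).** The masses of all regions ever created sum to at most $e^2\kappa qM$. Moreover, if growth monitor $i$ of a region of mass $N$ causes $t_i$ carvings, then $\sum_it_i\sigma_i\le qN$.

*Proof.* Consider Carve$(v,i)$. Either $i=1$, or monitor $i-1$ has just returned $\bot$ on the same graph. Since $r_i-2D=r_{i-1}+D$, (G2) and (G1) give
$$\mu(\mathrm{Core})\ge\sigma_{i-1},\qquad \mu(\mathrm{Out})<(1+1/\kappa)\sigma_i\le N/q.\tag{5}$$
A core consists of live vertices, which are then killed. So the cores carved in one region are disjoint, and their masses sum to at most $N$. By (3) and (5), $\sum_it_i\sigma_i\le q\sum_it_i\sigma_{i-1}\le qN$.

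Again by (3) and (5),
$$\mu(\mathrm{Out})^{1+1/\kappa}\le e^{2/\kappa}\sigma_i^{1+1/\kappa}\le e^{2/\kappa}\mu(\mathrm{Core})\,N^{1/\kappa}.$$
Summing over the children of the region, whose masses we denote by $N'$, gives
$$\sum(N')^{1+1/\kappa}\le e^{2/\kappa}N^{1+1/\kappa}.$$

By (5), a region at depth $h\ge1$ has mass less than $M/q^h$. Its mass is at least 1, so $h<\kappa$. At each depth, the sum of $N^{1+1/\kappa}$ over all regions is therefore at most $e^2M^{1+1/\kappa}=e^2qM$. There are at most $\kappa$ depths. ∎

**Lemma 7 (few phases).** A region has at most $16q^2+1$ phases.

*Proof.* Let
$$\Psi=\sum_{(y,a)\in U^2:\ d_H(y,a)\le5R}\mu(y)\mu(a).$$
This quantity lies in $[0,N^2]$ and never increases.

Suppose a phase ends because cluster monitor $j$ returns $x$. At that moment let
$$Y=B_H(x,R),\qquad A'=\{a\in A_j:d_H(x,a)>6R\}.$$
By (4), $\mu(Y)\ge N/(2q)$. By (C1), and by (4) at the start of the phase, $\mu(A')\ge N/(8q)$.

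Take $y\in Y$ and $a\in A'$. At the start of the phase,
$$d_0(y,a)\le d_0(y,x)+d_0(x,c_j)+d_0(c_j,a)\le R+3R+R=5R.$$
At its end, $d_H(y,a)\ge d_H(x,a)-d_H(x,y)>5R$. So $\Psi$ fell by at least $\mu(Y)\mu(A')\ge N^2/(16q^2)$ during the phase. At most $16q^2$ phases can therefore end. ∎

**Lemma 8 (time).** The total time is $\tilde O(\tau q^4M)$. The total number of monitors and polls is $\tilde O(q^4M)$.

*Proof.* Consider a region of mass $N$. It has at most $N$ vertices and edges in total.

- *Polls.* The region is repaired at most $N+1$ times and carves at most $N$ times. It therefore makes $O((L+q)N)$ polls.
- *Growth monitors.* Maintaining them costs $\tilde O(\tau N)$, by Lemma 4. Monitor $i$ makes $O(\Lambda(t_i+1))$ checks, each of cost $\tilde O(\sigma_i)$. By Lemma 6, these checks cost $\tilde O(qN)$ in total.
- *Carving.* By (5), computing and copying the three balls in Carve$(v,i)$ costs $\tilde O(\sigma_i)$. The total is again $\tilde O(qN)$.
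- *Phases.* By Lemma 7, the region creates $O(q^3)$ clusters and cluster monitors. Each costs $\tilde O(\tau N)$ to build and maintain. A cluster monitor returns at most one item, so it makes $O(\Lambda)$ checks, each of cost $\tilde O(N)$.

The region thus costs $\tilde O(\tau q^3N)$, and it has $\tilde O(q^3N)$ monitors and polls. Sum over all regions using Lemma 6. ∎

**Proof of Theorem 2.** We first bound the probability of a failure. By Lemma 8, the first failure, if there is one, occurs in one of the first $n^4$ monitors created, during its first $n^4$ polls.

Fix $s\le n^4$, and condition on the execution up to the creation of the $s$-th monitor. Its parameters are now fixed, and its seed is fresh. Regard the adversary and the entire rest of the algorithm, including all other monitors, as its environment. This environment sees only the monitor's answers. So Lemmas 3 and 4 apply with $T=n^4$. A union bound over $s$ shows that the probability of any failure is at most
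$$n^8\big(2ne^{-\Lambda}+(n+2)2^{-\Lambda}\big)\le n^{10}2^{-\Lambda}\le n^{-c}.$$

If no monitor fails, Lemma 5 gives a $(D,\alpha)$-cover with $\alpha=14(3L+1)=O(k\log k)$. Lemma 8 gives total time $\tilde O(\tau mn^{1/k})$.

For the membership test, each region stores a static dictionary from its vertices to local indices, and each cluster is stored as a bit array over these indices. Their cost is within the bound of Lemma 8. Given $u$ and $v$, we find the home of $u$, the index $j(u)$, and the bit of $v$ in $O(1)$ time. ∎

## 6. The distance oracle, and a lower bound for covers

**Proof of Theorem 1.** Let $W$ be the largest edge length, and let $J=\lceil\log_2(nW)\rceil=O(\log n)$. Run an independent copy of Theorem 2 for each $D=2^i$ with $0\le i\le J$. For each copy, the adversary and the other copies together form an adaptive adversary. So with high probability all copies are correct at all times, and the total time is $mn^{1/k+o(1)}$.

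For a query $(u,v)$, answer 0 if $u=v$. Otherwise call scale $i$ *near* if $v\in\mathrm{Cl}(u)$ at that scale. If scale $i$ is near, then $d_G(u,v)\le\alpha2^i$. If it is not near, then $d_G(u,v)>2^i$.

- If scale $J$ is not near, then $u$ and $v$ are disconnected. Answer $\infty$.
- If scale 0 is near, then $1\le d_G(u,v)\le\alpha$. Answer $\alpha$.
- Otherwise run a binary search, keeping a lower index that is not near and an upper index that is near. It ends at an $i$ with $2^{i-1}<d_G(u,v)\le\alpha2^i$. Answer $\alpha2^i$.

The stretch is at most $2\alpha=O(k\log k)$, and the query time is $O(\log J)=O(\log\log n)$. Queries only read the covers, so any number of them is allowed. ∎

Earlier evidence that the Thorup–Zwick running time is near-optimal for oracles, such as [ABF23], assumed the 3SUM hypothesis, which has since been refuted [AV26]. For covers, a standard girth argument gives an unconditional bound.

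**Proposition 9.** There is a constant $c_0>0$ and an infinite family of 3-regular unweighted graphs with the following property. For each $1\le\alpha\le c_0\log n$ there is a $D$ for which every $(D,\alpha)$-cover has total size $n^{1+\Omega(1/\alpha)}$.

*Proof.* Take 3-regular graphs of girth $g=\Omega(\log n)$ [ES63]. Let $D=\lfloor(g-2)/(2\alpha)\rfloor$, which is at least 1 if $c_0$ is small. A cluster $C$ lies in a ball of radius $\alpha D\le(g-2)/2$, so it induces a forest.

Suppose a nonempty set $S$ and all its neighbors lie in $C$. At least $3|S|-(|S|-1)>2|S|$ edges meet $S$, and they form a forest. So $S$ and its neighbors together number at least $2|S|$.

Apply this $D$ times, starting from $S=\{u:\mathrm{Cl}(u)=C\}$. It gives $|C|\ge2^D|S|$. Summing over the clusters gives total size at least $2^Dn=n^{1+\Omega(1/\alpha)}$. ∎

## References

- [ABF23] A. Abboud, K. Bringmann, N. Fischer. Stronger 3-SUM lower bounds for approximate distance oracles via additive combinatorics. STOC 2023.
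- [AP90] B. Awerbuch, D. Peleg. Sparse partitions. FOCS 1990.
- [AV26] J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783.
- [BGJ+22] J. van den Brand, Y. Gao, A. Jambulapati, Y. T. Lee, Y. P. Liu, R. Peng, A. Sidford. Faster maxflow via improved dynamic spectral vertex sparsifiers. STOC 2022. arXiv:2112.00722.
- [BKM+22] A. Beimel, H. Kaplan, Y. Mansour, K. Nissim, T. Saranurak, U. Stemmer. Dynamic algorithms against an adaptive adversary: generic constructions and lower bounds. STOC 2022. arXiv:2111.03980.
- [BPS21] A. Bernstein, M. Probst Gutenberg, T. Saranurak. Deterministic decremental SSSP and approximate min-cost flow in almost-linear time. FOCS 2021. arXiv:2101.07149.
- [Che18] S. Chechik. Near-optimal approximate decremental all pairs shortest paths. FOCS 2018.
- [ChZ20] S. Chechik, T. Zhang. Dynamic low-stretch spanning trees in subpolynomial time. SODA 2020.
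- [Chu21] J. Chuzhoy. Decremental all-pairs shortest paths in deterministic near-linear time. STOC 2021. arXiv:2109.05621.
- [Coh97] E. Cohen. Size-estimation framework with applications to transitive closure and reachability. JCSS, 1997.
- [CZ23] J. Chuzhoy, R. Zhang. A new deterministic algorithm for fully dynamic all-pairs shortest paths. STOC 2023.
- [ES63] P. Erdős, H. Sachs. Reguläre Graphen gegebener Taillenweite mit minimaler Knotenzahl. Wiss. Z. Univ. Halle, 1963.
- [ES81] S. Even, Y. Shiloach. An on-line edge-deletion problem. JACM, 1981.
- [FMP+18] M. Fahrbach, G. L. Miller, R. Peng, S. Sawlani, J. Wang, S. C. Xu. Graph sketching against adaptive adversaries applied to the minimum degree algorithm. FOCS 2018. arXiv:1804.04239.
- [HKMMS20] A. Hassidim, H. Kaplan, Y. Mansour, Y. Matias, U. Stemmer. Adversarially robust streaming algorithms via differential privacy. NeurIPS 2020.
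- [HLRS26] B. Haeupler, Y. Long, A. Roeyskoe, T. Saranurak. A constant-approximation distance labeling scheme under polynomially many edge failures. arXiv:2604.01829.
- [HLS24] B. Haeupler, Y. Long, T. Saranurak. Dynamic deterministic constant-approximate distance oracles with $n^\epsilon$ worst-case update time. FOCS 2024. arXiv:2402.18541.
- [HMP01] T. Hagerup, P. B. Miltersen, R. Pagh. Deterministic dictionaries. J. Algorithms, 2001.
- [Kin99] V. King. Fully dynamic algorithms for maintaining all-pairs shortest paths and transitive closure in digraphs. FOCS 1999.
- [KMP24] R. Kyng, S. Meierhans, M. Probst Gutenberg. A dynamic shortest paths toolbox: low-congestion vertex sparsifiers and their applications. STOC 2024.
- [LN22] J. Łącki, Y. Nazari. Near-optimal decremental hopsets with applications. ICALP 2022.
- [MT07] F. McSherry, K. Talwar. Mechanism design via differential privacy. FOCS 2007.
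- [Sey95] P. D. Seymour. Packing directed circuits fractionally. Combinatorica, 1995.
- [TZ05] M. Thorup, U. Zwick. Approximate distance oracles. JACM, 2005.
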